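\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pfaff}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{The positivity problem for global conformal invariants:\\ Universality and undecidability.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alexakis' proof of the Deser--Schwimmer conjecture describes all global conformal invariants. We ask which of them are bounded from below, and so can serve as energies. We prove that in large even dimensions the answer is as complicated as it can possibly be. The compact sets which occur as rational slices of the cone of nonnegative invariants are exactly the convex ones whose complement can be listed by an algorithm.

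Consequently, in each sufficiently large even dimension, boundedness from below is undecidable, optimal constants can be non-computable, and the Deser--Schwimmer decomposition has no analogue for inequalities. For integrals of local Riemannian invariants the same results hold in every dimension $n\ge2$, in one fixed weight, and within any conformal class.
\end{abstract}
\tableofcontents

\section{Introduction}

A {\it local Riemannian invariant} of weight $-w$ is a finite linear combination $P(g)$ of complete contractions
\begin{equation}\label{contr}
contr(\nabla^{(m_1)}R\otimes\dots\otimes\nabla^{(m_r)}R),\qquad \textstyle\sum_i(m_i+2)=w .
\end{equation}
We call it {\it rational} if its coefficients are rational. In dimension $n$, an invariant $W$ of weight $-n$ is a {\it local conformal invariant} if $W(e^{2\phi}g)=e^{-n\phi}W(g)$ for all $g,\phi$. Suppose that $P$ has weight $-n$ and that $\int_{M^n}P(g)dV_g$ is conformally invariant on all closed manifolds. Deser and Schwimmer \cite{ds} conjectured, and Alexakis \cite{a4,abook} proved, that then
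\begin{equation}\label{DS}
P(g)=W(g)+div_iZ^i(g)+c\cdot\Pf(R),
\end{equation}
with $W$ a local conformal invariant and $Z$ a natural vector field.

To use such an integral in a variational problem one must also know whether it is bounded from below. When $n=4$ the only possibility for $W$ is a multiple of the squared norm of the Weyl tensor, so the answer is immediate. In general, the invariants with nonnegative integral form a closed convex cone in a finite-dimensional vector space, and one would like to describe this cone. The natural hope is for a companion to (\ref{DS}), stating that each of its elements becomes pointwise nonnegative after the addition of a divergence. We show that this hope is false, and that no algorithmic criterion can replace it.

A closed set $\K\subset\R^k$ is {\it effectively closed} if some algorithm lists a sequence of open balls, with rational centers and radii, whose union is $\R^k\setminus\K$. Given invariants $W_0,\dots,W_k$ and $\lambda\in\R^k$, we write
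$$W_\lambda=W_0+\lambda_1W_1+\dots+\lambda_kW_k,$$
and we use the same convention for other letters. Our main result is:

\begin{theorem}\label{thm1}
For every $k\ge1$ there is an $n_0$ such that, for every even $n\ge n_0$ and every compact set $\K\subset\R^k$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\K$ is convex and effectively closed.
\item[(b)] There are rational local conformal invariants $W_0,\dots,W_k$ of weight $-n$ such that $\K$ is the set of $\lambda$ for which $\int_{S^n}W_\lambda(g)dV_g\ge0$ for all metrics $g$ on $S^n$.
\item[(c)] There are rational local conformal invariants $W_0,\dots,W_k$ of weight $-n$ with the following two properties. If $\lambda\in\K$, then $\int_{M}W_\lambda(g)dV_g\ge0$ on every closed $(M^n,g)$. If $\lambda\notin\K$, then this integral is unbounded from below on every $C^2$-neighborhood of every metric on every closed $M^n$.
\end{enumerate}
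\end{theorem}

If conformal invariance is dropped, no restriction on the dimension is needed:

\begin{theorem}\label{thm2}
For every $k\ge1$ there is a $w$ such that, in every dimension $n\ge2$, the equivalence of (a), (b), (c) holds with rational local Riemannian invariants of weight $-w$ in place of local conformal invariants. In (c), the unboundedness already occurs among the metrics conformal to the given one.
\end{theorem}

\begin{corollary}\label{cor}
Let $n$ be even and sufficiently large.
\begin{enumerate}
\item Let $c>0$ be the limit of a computable decreasing sequence of rationals. Then $c$ is the optimal constant in an inequality $c\int W'dV\le\int WdV$ between two rational local conformal invariants, valid on all closed $n$-manifolds.
\item No algorithm decides whether the integral of a given rational local conformal invariant of weight $-n$ is bounded from below on the metrics of $S^n$. The same is true with ``nonnegative'' in place of ``bounded from below''.
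\item There is a rational local conformal invariant $W$, with nonnegative integral on every closed $n$-manifold, for which no pointwise inequality
\begin{equation}\label{cert}
W(g)\ge div_iZ^i(g)+c\cdot\Pf(R)
\end{equation}
holds for all $g$. Here $c$ may be any constant, and $Z$ any natural vector field which depends smoothly on a finite jet of $g$.
\end{enumerate}
The same statements, without the Pfaffian, hold for local Riemannian invariants of a suitable fixed weight in every dimension $n\ge2$.
\end{corollary}

The dimension $n_0$ and the weight $w$ come from a universal Diophantine equation. They are very large, and we do not estimate them. In particular, Theorem \ref{thm1} does not address conformal invariants in dimensions six or eight.
\medskip

{\bf An outline of the paper:} Both Theorems are derived in section \ref{sec2} from one ``fundamental Proposition \ref{fund}'', which concerns polynomials in the derivatives of one function of one variable. In section \ref{sec3} we reduce this Proposition to three Lemmas, which are proven in section \ref{sec4}. The Appendix contains two auxiliary facts.
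\medskip

{\bf A simplified description of the argument:} Restrict a scalar invariant to the geodesics. Since the geodesic flow preserves volume, every one-dimensional integral inequality yields an inequality on every closed manifold. If the one-dimensional inequality fails, rapidly oscillating metrics make the geometric one fail too.

The integers enter the one-dimensional problem through the fact that $\sin(xt)/\sin t$ is smooth only when $x\in\Z$. We penalize the differential equations which describe such functions, and we reward the solutions of a Diophantine equation. The main estimate shows that, where there is no true solution to collect it, the reward is controlled by the maximal function of the penalty.
\medskip

{\bf Broad Discussion:} The known structure theorems for integrals of local invariants concern {\it identities}. Besides (\ref{DS}), they include Gilkey's characterization of the integrands whose integral does not depend on the metric \cite{gilkey}; for submanifolds see \cite{mn,cklty}. In each case a property of the integral has a pointwise explanation, up to a divergence. Pointwise {\it inequalities} are decidable by Tarski's theorem \cite{tarski}.

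Integral inequalities have been studied one functional at a time. Examples are Branson's work on determinants \cite{branson}, the conformal sphere theorem of Chang, Gursky and Yang \cite{cgy}, and Martino's proof that a four-dimensional Willmore energy is unbounded from below \cite{martino}. For the variational theory of higher order scale-invariant energies see \cite{lan}. We know of no earlier undecidability result for inequalities between integrals of local invariants. The results of Nabutovsky and Weinberger \cite{nw} are of a different kind: they use unsolvable problems in topology to study the critical points of fixed functionals.

The closest precedents lie outside geometry. Hatami and Norine \cite{hn} used Hilbert's tenth problem to prove that linear inequalities between graph densities are undecidable, and deduced that positivity certificates need not exist. Hochman and Meyerovitch \cite{hm} characterized the entropies of multidimensional shifts of finite type by the computability condition which appears in Corollary \ref{cor}. We have taken the form of our statements from these two papers. The encoding of integers by solutions of differential equations goes back to Adler \cite{adler} and Denef--Lipshitz \cite{dl}. Averaging over the geodesic flow is the classical method of E.~Hopf \cite{hopf}, and normalizing a conformal class by the norm of its Weyl tensor is also classical.

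\section{The fundamental Proposition.}\label{sec2}

\subsection{Definitions and Terminology.}

\begin{definition}
A differential polynomial in $u=(u_1,\dots,u_N)$ is a polynomial with rational coefficients in the symbols $u_i^{(j)}$, $j\ge0$. It has bidegree $(d,e)$ if each of its monomials has $d$ factors, carrying $e$ derivatives in total. We write $p[u]$ for its value on a smooth function $u$ of one variable.
\end{definition}

\begin{definition}
A stationary system $(Y,\mu,X)$ consists of a smooth manifold $Y$, a finite smooth measure $\mu$, and a vector field $X$ which preserves $\mu$ and almost all of whose orbits are defined for all time. For a smooth function $u$ on $Y$, we define $p[u]$ by substituting $X^ju_i$ for $u_i^{(j)}$.
\end{definition}

\begin{proposition}\label{fund}
Let $k\ge1$ and $\varsigma\in\{0,2\}$. There are even integers $d,e>0$, with $d+e\equiv\varsigma \pmod 4$, for which the following holds. For every compact, convex, effectively closed $\K\subset\R^k$ there are differential polynomials $p_0,\dots,p_k$ in one function $f$, of bidegree $(d,e)$, such that:
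\begin{enumerate}
\item If $\lambda\in\K$, then $\int_Yp_\lambda[f]\,d\mu\ge0$ for every stationary system and every $f\in C^\infty(Y)$ for which all monomials of bidegree $(d,e)$ are integrable.
\item If $\lambda\notin\K$, then there is a real trigonometric polynomial $f$ without constant term such that $p_\lambda[f]<0$ everywhere on $\R$.
\end{enumerate}
\end{proposition}

\subsection{Theorems \ref{thm1} and \ref{thm2} follow from Proposition \ref{fund}.}

Clearly (c) implies (b). We assume (a) and derive (c) in three steps. Let $p_0,\dots,p_k$ be given by Proposition \ref{fund}, and put $s=d+e$.
\medskip

{\it Step 1: The construction of the invariants.} Let $(U,\hat g)$ be a Riemannian $n$-manifold and $\varphi\in C^\infty(U)$. Let $Y$ be the unit sphere bundle and $X$ the geodesic vector field. Let $\mu$ be the Liouville measure, normalized so that the fibers have mass one. Put $f=X\varphi$, so that
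$$X^jf(v)=\hat\nabla^{(j+1)}\varphi(v,\dots,v).$$
If $p$ has bidegree $(d,e)$, then on each fiber $p[f]$ is a homogeneous polynomial of degree $s$ in $v$. We denote its mean over the fiber by $\langle p\rangle(\hat g,\varphi)$.

The mean of $v^{i_1}\cdots v^{i_s}$ is the sum, over all pairings of the indices, of the corresponding products of $\hat g^{ij}$, divided by $n(n+2)\cdots(n+s-2)$. Hence $\langle p\rangle$ is a rational linear combination of complete contractions of $d$ factors $\hat\nabla^{(j)}\varphi$, with $s$ derivatives in total. Whenever $p[f]$ is integrable,
\begin{equation}\label{fubini}
\int_U\langle p\rangle(\hat g,\varphi)\,dV_{\hat g}=\int_Yp[f]\,d\mu .
\end{equation}

For Theorem \ref{thm2} we take $\varsigma=0$, $U=M$, $\hat g=g$, and we let $\varphi$ be the scalar curvature. Then $W_i=\langle p_i\rangle(g,\varphi)$ is a rational local Riemannian invariant of weight $-(s+2d)$. This weight depends only on $k$.

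For Theorem \ref{thm1} we choose $n_0$ larger than $5s+8d$ for both values of $\varsigma$, and we take $\varsigma\equiv n\pmod 4$. Let $\mathcal W$ be the Weyl tensor, viewed as a symmetric operator on $2$-forms, and put
\begin{equation}\label{confdata}
\Omega=\tr\mathcal W^2,\qquad U=\{\Omega>0\},\qquad \hat g=\Omega^{1/2}g,\qquad \varphi=\Omega^{-2}\tr\mathcal W^4 .
\end{equation}
Since $\mathcal W(e^{2\phi}g)=e^{-2\phi}\mathcal W(g)$, the objects $U,\hat g,\varphi$ depend only on the conformal class. Also $dV_{\hat g}=\Omega^{n/4}dV_g$. On $U$ we define
$$W_i(g)=\Omega^{n/4}\langle p_i\rangle(\hat g,\varphi).$$

The difference $\hat\nabla-\nabla$ is linear in $\Omega^{-1}d\Omega$. By induction on $j$, the tensor $\Omega^{2+j}\hat\nabla^{(j)}\varphi$ is therefore a rational linear combination of partial contractions of $g$, $R$ and the covariant derivatives of $R$. The $s/2$ contractions with $\hat g^{-1}$ contribute a factor $\Omega^{-s/4}$. Thus
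\begin{equation}\label{poly}
W_i=\Omega^{(n-5s-8d)/4}\,Q_i,
\end{equation}
where $Q_i$ is a rational local Riemannian invariant. The exponent is a positive integer, so (\ref{poly}) extends $W_i$ by zero outside $U$. By construction $W_i(e^{2\phi}g)=e^{-n\phi}W_i(g)$. Hence $W_i$ is a rational local conformal invariant of weight $-n$.
\medskip

{\it Step 2: Positivity for $\lambda\in\K$.} In the Riemannian case $Y$ is compact, so the claim follows from (\ref{fubini}) and Proposition \ref{fund}(1).

In the conformal case $\hat g$ has finite volume but may be incomplete. By Lemma \ref{complete} in the Appendix, $(Y,\mu,X)$ is nonetheless a stationary system. By the count which gave (\ref{poly}), every monomial of bidegree $(d,e)$ in $f$ is $O(\Omega^{-(5s+8d)/4})$, and so is integrable. The claim again follows from (\ref{fubini}) and Proposition \ref{fund}(1).
\medskip

{\it Step 3: Unboundedness for $\lambda\notin\K$.} Let $g$ be a metric on a closed manifold $M$ and let $o\in M$. In both cases $\varphi$ is a smooth function of the metric and the curvature tensor at a point, as long as $\Omega>0$ in the conformal case.

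For a covector $\xi$ and a symmetric $2$-tensor $h$, let $\sigma(\xi,h)$ be the change of the curvature at the origin caused by adding $\frac12(\xi\cdot y)^2h$ to the metric. The tensors $\sigma(\xi,h)$ span the space of algebraic curvature tensors. Indeed, each such tensor is produced by a quadratic perturbation of the metric, and squares of linear forms span the quadratic forms. We need $\xi,h$ such that
\begin{equation}\label{nondeg}
\frac{\partial\varphi}{\partial R}\big(\sigma(\xi,h)\big)\ne0\quad\text{at }o .
\end{equation}

In the Riemannian case we take $h=g$ and any $\xi\neq0$; the left hand side is then $-(n-1)|\xi|^2$. In the conformal case, $\varphi$ is a non-constant rational function of $R$. To see this, take a nonzero Weyl tensor $\mathcal W_0$ on $\R^4$: the values of $\varphi$ on $\mathcal W_0\oplus0$ and on $\mathcal W_0\oplus\mathcal W_0\oplus0$ are positive and differ by a factor of $2$. So after an arbitrarily $C^2$-small change of $g$ we have $\Omega>0$ and $\partial\varphi/\partial R\ne0$ at $o$, and then (\ref{nondeg}) holds for some $\xi,h$.

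Choose coordinates $y$ on a small ball about $o$, with closure in $U$, such that $dy^1=\xi$ at $o$. Extend $h$ to this ball, keeping $h=g$ in the Riemannian case. Let $\chi$ be a cutoff function supported in the ball, with $\chi(o)=1$. Let $f_*$ be the trigonometric polynomial of Proposition \ref{fund}(2), and let $F$ be a trigonometric polynomial with $F'''=f_*$. Put
$$g_\varepsilon=g+\varepsilon^5\chi\,F(\theta)\,h,\qquad \theta=\varepsilon^{-2}y^1 .$$
Then $g_\varepsilon\to g$ in $C^2$, and in the Riemannian case $g_\varepsilon$ is conformal to $g$.

We write $O(\varepsilon^a)$ for $\varepsilon^a$ times a smooth function of $(y,\theta,\varepsilon)$ which is periodic in $\theta$. A coordinate derivative takes $O(\varepsilon^a)$ to $O(\varepsilon^{a-2})$. We have
$$R(g_\varepsilon)=R(g)+\varepsilon\chi F''(\theta)\sigma(dy^1,h)+O(\varepsilon^2).$$
Therefore
$$\varphi_\varepsilon=\varphi+\varepsilon\beta(y)F''(\theta)+O(\varepsilon^2),\qquad \hat g_\varepsilon=\hat g+O(\varepsilon),$$
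where $\beta(o)\neq0$ by (\ref{nondeg}). The Christoffel symbols of $\hat g_\varepsilon$ are $O(\varepsilon^{-1})$. Induction on $j\ge0$ now gives
$$\hat\nabla_\varepsilon^{(j+1)}\varphi_\varepsilon=\varepsilon^{-1-2j}\Big(\beta\, f_*^{(j)}(\theta)\,(dy^1)^{\otimes(j+1)}+O(\varepsilon)\Big).$$
Since $p_\lambda$ has bidegree $(d,e)$, we obtain
$$\langle p_\lambda\rangle(\hat g_\varepsilon,\varphi_\varepsilon)=\varepsilon^{-d-2e}\Big(c_{n,s}\,\beta^d\,|dy^1|_{\hat g}^s\;p_\lambda[f_*](\theta)+O(\varepsilon)\Big).$$
Here $c_{n,s}>0$ is the mean of the $s$-th power of a coordinate on the unit sphere. Now $d$ is even, and $p_\lambda[f_*]$ is bounded above by a negative constant. Outside the ball the metric has not changed. Hence $\int_MW_\lambda(g_\varepsilon)dV_{g_\varepsilon}\to-\infty$. This proves (c).
\medskip

{\it Proof that (b) implies (a):} The set in (b) is an intersection of sets defined by affine inequalities, so it is closed and convex.

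Consider the symmetric $2$-tensors on $\R^{n+1}$ which have rational polynomial coefficients and are positive definite at the points of $S^n$. They can be listed by an algorithm, and their restrictions are $C^\infty$-dense among the metrics on $S^n$. For each of them, the numbers $\int W_i(g)dV_g$ are integrals of explicit smooth algebraic functions, so they can be computed to any precision. We can therefore list all rational balls on whose closure $\int W_\lambda(g)dV_g<0$ for one of these metrics. The union of these balls is $\R^k\setminus\K$. $\Box$

\subsection{Derivation of Corollary \ref{cor}.}

If $c$ is as in part 1, then $\K=[0,c]$ is effectively closed. We apply (c) and take $W=W_0$, $W'=-W_1$. This proves part 1.

For part 2 we take $c=\sum_{j\notin H}4^{-j}$, where $H\subset\mathbb N$ is the halting set. This number is the limit of a computable decreasing sequence of rationals, and it is not computable. An algorithm as in part 2, applied to $W_\lambda$ with $\lambda$ rational, would decide whether $\lambda\in[0,c]$. It would therefore compute $c$ by bisection.

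For part 3 we take $\K=[0,\pi]$. Let $\mathcal S$ be the set of $\lambda\in\R$ for which $W_\lambda$ satisfies some inequality (\ref{cert}). For such $\lambda$ the integral of $W_\lambda$ over $S^n$ is bounded from below, so $\mathcal S\subset[0,\pi]$.

By Lemma \ref{smooth} in the Appendix, we may assume that $Z$ is a linear combination of a fixed finite list of partial contractions. Then $\lambda\in\mathcal S$ if and only if there exist real coefficients for which one polynomial inequality holds on all jets, of a fixed order, of metrics with $g_{ij}(0)=\delta_{ij}$. By the Tarski--Seidenberg theorem, $\mathcal S$ is a finite union of points and intervals with algebraic endpoints. Since $\pi$ is transcendental, $\mathcal S$ misses an interval $(\pi-\delta,\pi]$. Any rational $\lambda>0$ in this interval gives the required $W=W_\lambda$.

The Riemannian statements follow in the same way from Theorem \ref{thm2}. $\Box$

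\section{Proof of Proposition \ref{fund}: Reduction to three Lemmas.}\label{sec3}

{\bf General Discussion of Ideas:} Lemma \ref{dioph} describes $\K$ by the integer zeros of a polynomial. Lemma \ref{system} proves a pointwise version of Proposition \ref{fund} in which many unknown functions are allowed. Lemma \ref{multiplex} shows that one function can carry all of these unknowns, as the amplitudes of its high harmonics, without loss of homogeneity.

\subsection{The rigorous formulation of the Lemmas.}

For $x=(x_0,\dots,x_\nu)$, $\nu\ge k$, and $\lambda\in\R^k$ we write
$$\ell_x(\lambda)=x_0+\lambda_1x_1+\dots+\lambda_kx_k .$$
From now on $\K\subset\R^k$ is compact, convex and effectively closed.

\begin{lemma}\label{dioph}
There are integers $\nu\ge k$ and $\kappa\ge1$, depending only on $k$, such that for every $\K$ there is a polynomial $D\in\Z[x_0,\dots,x_\nu]$ of degree at most $\kappa$ with the following properties:
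\begin{enumerate}
\item If $m\in\Z^{\nu+1}$ and $D(m)=0$, then $\ell_m>1$ on $\K$.
\item If $\lambda\notin\K$, then there is an $m\in\Z^{\nu+1}$ with $D(m)=0$ and $\ell_m(\lambda)<0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{system}
There are positive integers $N,a$, depending only on $k$, with the following property. For every $\K$ and each $a'\in\{a,a+1\}$ there are differential polynomials $q,b_0,\dots,b_k$ in $N$ functions, involving at most second derivatives and of bidegree $(2a+4a',2a')$, such that $q$ is a sum of squares and:
\begin{enumerate}
\item Let $\lambda\in\K$, and let $u:[0,\infty)\to\R^N$ be smooth with $b_\lambda[u](0)<0$. Then for some $T>0$,
\begin{equation}\label{key}
\frac1T\int_0^T\sqrt{q[u]}\;dt\;\ge\;2\sqrt{-b_\lambda[u](0)} .
\end{equation}
\item If $\lambda\notin\K$, then there is an $N$-tuple $u$ of real trigonometric polynomials with $(q+b_\lambda)[u]<0$ everywhere.
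\end{enumerate}
\end{lemma}

\begin{lemma}\label{multiplex}
For every $N$ there are differential polynomials $V=(V_1,\dots,V_N)$ in one function, all of one bidegree, with the following property. Every $N$-tuple of real trigonometric polynomials is a $C^2$-limit of $N$-tuples $c\,V[f]$, where $c>0$ is a constant and $f$ is a real trigonometric polynomial without constant term.
\end{lemma}

\subsection{Derivation of Proposition \ref{fund} from Lemmas \ref{system} and \ref{multiplex}.}

We substitute $u=V[f]$ and define
$$p_0[f]=(q+b_0)[u],\qquad p_i[f]=b_i[u]\quad(1\le i\le k).$$
If $V$ has bidegree $(d_0,e_0)$, then these polynomials have bidegree
$$d=(2a+4a')d_0,\qquad e=(2a+4a')e_0+2a'.$$
Both numbers are even. Replacing $a'=a$ by $a'=a+1$ changes $d+e$ by $2$ modulo $4$. So one of the two choices gives $d+e\equiv\varsigma$.

Let $\lambda\notin\K$ and let $u$ be as in Lemma \ref{system}(2). The strict inequality persists when $u$ is replaced by a $C^2$-close tuple $cV[f]$. By homogeneity, $p_\lambda[f]<0$ everywhere. This is claim (2).

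For claim (1) we use Wiener's dominated ergodic theorem (\cite{wiener}; see \cite[\S1.6]{krengel}). It states that for a measure-preserving transformation of a finite measure space and $0\le\psi\in L^2$, the supremum of the ergodic averages of $\psi$ has $L^2$-norm at most $2\|\psi\|_2$.

Let $\Phi_t$ be the flow of $X$, on the invariant set of full measure where it is complete. Put $u=V[f]$. Both $q[u]$ and $b_\lambda[u]$ have bidegree $(d,e)$ in $f$, so they are integrable. The function $\psi=\sqrt{q[u]}$ is continuous, so its time averages are limits of ergodic averages for the transformations $\Phi_{2^{-j}}$. By Wiener's theorem and Fatou's lemma,
$$\psi^*:=\sup_{T>0}\frac1T\int_0^T\psi\circ\Phi_t\,dt\quad\text{satisfies}\quad\|\psi^*\|_2\le2\|\psi\|_2 .$$
Now let $\lambda\in\K$. Applying (\ref{key}) along each orbit, we get $-b_\lambda[u]\le\frac14(\psi^*)^2$ almost everywhere. Therefore
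$$-\int_Yb_\lambda[u]\,d\mu\le\frac14\|\psi^*\|_2^2\le\int_Yq[u]\,d\mu .$$
This is claim (1). $\Box$

\section{Proofs of Lemmas \ref{dioph}, \ref{system}, \ref{multiplex}.}\label{sec4}

\subsection{Proof of Lemma \ref{dioph}.}

Let $\mathcal A$ be the set of $m\in\Z^{k+1}$ such that $\ell_m>1$ on $\K$. Fix a closed rational cube which contains $\K$. By compactness, $m\in\mathcal A$ if and only if the part of the cube where $\ell_m\le1$ is covered by finitely many of the listed balls. For each finite set of balls this condition is decidable, by Tarski's theorem. So $\mathcal A$ is recursively enumerable.

If $\lambda\notin\K$, then some affine function with rational coefficients is positive on the compact convex set $\K$ and negative at $\lambda$. A large integer multiple of it gives an $m\in\mathcal A$ with $\ell_m(\lambda)<0$.

The Davis--Putnam--Robinson--Matiyasevich theorem \cite{mat} states that every recursively enumerable subset of $\Z^r$ is a coordinate projection of the set of integer zeros of an integer polynomial. We apply it to the universal recursively enumerable set, which consists of the pairs $(\iota,m)\in\mathbb N\times\Z^{k+1}$ such that the $\iota$-th algorithm lists $m$. We obtain a single polynomial $\tilde D(\iota,x_0,\dots,x_\nu)$. If the $\iota$-th algorithm lists $\mathcal A$, then the integer zeros of $D=\tilde D(\iota,\cdot)$ project onto $\mathcal A$ under $x\mapsto(x_0,\dots,x_k)$. This $D$ has both properties, and we may take $\kappa=\deg\tilde D$. $\Box$

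\subsection{Proof of Lemma \ref{system}.}

{\bf The construction:} Let $D,\nu,\kappa$ be as in Lemma \ref{dioph}. The index $j$ runs from $0$ to $\nu$. The unknowns are real functions $\rho,\xi_j,\eta_j$ and complex functions $\zeta,\zeta_j$, so that $N=4\nu+7$. Put
$$\varpi=\im(\bar\zeta\zeta'),\qquad G=\rho^{a}\varpi^{a'}.$$
On the set where $G\ne0$ we define
$$x_j=\frac{\xi_j}\rho,\qquad z=\frac\zeta\rho,\qquad z_j=\frac{\zeta_j}\rho,\qquad \gamma_j=\im z_j-\frac{\eta_j}\rho\,\im z,\qquad \omega=\frac\varpi{\rho^2}.$$
A dot denotes the derivative $\omega^{-1}d/dt$. We form two vectors and a weight:
\begin{align*}
E&=\big(\dot G/G,\ \ \dot\omega/\omega,\ \ (\dot x_j),\ \ \dot z-iz,\ \ (\dot z_j-ix_jz_j),\ \ (\dot\gamma_j)\big),\\
I&=\big(D(x),\ \ |z|^2-1,\ \ (|z_j|^2-1),\ \ (\gamma_j)\big),\\
\Theta&=C(1+|x|^2)^{\kappa+2}.
\end{align*}
Here $C$ is a large integer, to be chosen below. Finally we put
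\begin{equation}\label{qb}
q=G^2\Theta^2|E|^2,\qquad b_\lambda=G^2\big(\Theta^2|I|^2+\ell_x(\lambda)\big).
\end{equation}

The entries of $\Theta E$, $\Theta I$ and $x$ are polynomials in $u,u',u''$ divided by powers of $\rho$ and $\varpi$. These powers are bounded in terms of $\kappa$ alone; note that $\dot G/G=a\dot\rho/\rho+a'\dot\varpi/\varpi$. We fix $a$ larger than all of them. Then $q$ and $b_\lambda$ extend to polynomials which vanish where $G=0$, and $q$ is a sum of squares.

The quantities $E,I,x$ are homogeneous of bidegree $(0,0)$, and $G$ has bidegree $(a+2a',a')$. So $q$ and the $b_i$ have the stated bidegree.
\medskip

{\bf Proof of claim (2):} Let $m$ be as in Lemma \ref{dioph}(2), and take
$$\rho=1,\quad \zeta=e^{it},\quad \xi_j=m_j,\quad\zeta_j=e^{im_jt},\quad\eta_j=\frac{\sin(m_jt)}{\sin t}.$$
These are trigonometric polynomials, because the $m_j$ are integers. We have $G=\omega=1$, $E=0$ and $I=0$. Hence $q+b_\lambda=\ell_m(\lambda)<0$.
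\medskip

{\bf Proof of claim (1):} Fix $r\ge1$ with $1+|\lambda|^2\le r^2$ on $\K$. A superscript $\circ$ denotes the value at $t=0$. Put
$$Q=1+|x^\circ|^2,\qquad \epsilon=160\cdot3^{\kappa+2}\,\frac{rQ}{\Theta^\circ}=\frac{160\cdot3^{\kappa+2}\,r}{C\,Q^{\kappa+1}} .$$
These are well defined, since $b_\lambda^\circ<0$ forces $G^\circ\ne0$. We take $C$ so large that $\epsilon\le1/100$ for every $Q\ge1$.

We have $|\ell_{x^\circ}(\lambda)|\le r|x^\circ|\le(rQ)^2$. Together with $b^\circ_\lambda<0$ and (\ref{qb}), this gives
\begin{equation}\label{init}
\ell_{x^\circ}(\lambda)<0,\qquad |I^\circ|\le\epsilon,\qquad \sqrt{-b_\lambda^\circ}\le|G^\circ|\,rQ .
\end{equation}
Take $T=20/|\omega^\circ|$, and suppose that (\ref{key}) fails for this $T$. Then
\begin{equation}\label{small}
\int_0^T\sqrt q\;dt<2T\,|G^\circ|\,rQ .
\end{equation}
We derive a contradiction in three steps.
\medskip

{\it Step 1: The differential equations hold approximately.} Let $[0,T']\subset[0,T]$ be the largest interval on which
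\begin{equation}\label{boot}
|G|\ge\tfrac12|G^\circ|,\qquad \tfrac12|\omega^\circ|\le|\omega|\le2|\omega^\circ|,\qquad|x-x^\circ|\le1 .
\end{equation}
On this interval $1+|x|^2\ge Q/3$, so $\Theta\ge3^{-\kappa-2}\Theta^\circ$. Since $\sqrt q=|G|\Theta|E|$, we deduce from (\ref{small}) that
\begin{equation}\label{L1}
\int_0^{T'}|E|\,|\omega|\,dt\le 2|\omega^\circ|\cdot\frac{2\cdot3^{\kappa+2}}{|G^\circ|\Theta^\circ}\cdot2T|G^\circ|rQ=\epsilon .
\end{equation}
Thus each of $\log|G|$, $\log|\omega|$, $x$ stays within $\epsilon$ of its initial value. All the inequalities in (\ref{boot}) are therefore strict at $T'$, and so $T'=T$.

We now use $\tau=\int_0^t\omega\,dt$ as the independent variable, so that the dot is $d/d\tau$. The variable $\tau$ ranges over an interval $J$ which has $0$ as an endpoint and has length between $10$ and $40$. By (\ref{L1}), $\int_J|E|\,d\tau\le\epsilon$.

By (\ref{init}), $z^\circ$ and $z_j^\circ$ lie within $\epsilon$ of unit complex numbers $e^{i\alpha}$ and $e^{i\alpha_j}$. Put $\phi_j=\int_0^\tau x_j\,d\tau$. The derivative of $e^{-i\phi_j}z_j$ is $e^{-i\phi_j}(\dot z_j-ix_jz_j)$, and $|\phi_j-x_j^\circ\tau|\le40\epsilon$. The same argument applies to $e^{-i\tau}z$. We conclude that on $J$:
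\begin{equation}\label{approx}
|z-e^{i(\alpha+\tau)}|\le2\epsilon,\qquad |z_j-e^{i(\alpha_j+x_j^\circ\tau)}|\le42\epsilon,\qquad|\gamma_j|\le2\epsilon .
\end{equation}

{\it Step 2: $x^\circ$ is close to an integer vector.} Since $10-2>2\pi$, the function $\sin(\alpha+\tau)$ has two consecutive zeros in $J$, both at distance at least $1$ from the endpoints. We have $\sin4\epsilon>2\epsilon$. So by (\ref{approx}) and the intermediate value theorem, $\im z$ vanishes within $4\epsilon$ of each of these zeros. We obtain $\tau_1,\tau_2\in J$ with
$$\im z(\tau_1)=\im z(\tau_2)=0,\qquad|\tau_2-\tau_1-\pi|\le8\epsilon .$$
At these two points $\im z_j=\gamma_j$, whatever the size of $\eta_j$. By (\ref{approx}),
$$|\sin(\alpha_j+x_j^\circ\tau_1)|\le44\epsilon,\qquad|\sin(\alpha_j+x_j^\circ\tau_2)|\le44\epsilon .$$
Hence $|\sin(x_j^\circ(\tau_2-\tau_1))|\le88\epsilon$, and so $|\sin(\pi x_j^\circ)|\le88\epsilon+8\epsilon|x_j^\circ|$. The distance from a real number $y$ to $\Z$ is at most $\frac12|\sin\pi y|$. Thus there is an $m\in\Z^{\nu+1}$ with
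\begin{equation}\label{near}
|x^\circ-m|\le48(\nu+1)\,\epsilon\, Q=\frac{c_1}{C\,Q^{\kappa}},
\end{equation}
where $c_1$ depends only on $k$ and $r$.
\medskip

{\it Step 3: The contradiction.} There is a constant $c_2$, depending only on $D$, such that $|\nabla D|\le c_2Q^\kappa$ on the unit ball about $x^\circ$. We require in addition that $C>2c_1(r+c_2)$. The conditions on $C$ do not involve $u$ or $\lambda$.

By (\ref{init}) and (\ref{near}), $|D(m)|\le\epsilon+c_1c_2/C<1$. Since $D(m)$ is an integer, $D(m)=0$. By Lemma \ref{dioph}(1), $\ell_m(\lambda)>1$. Therefore
$$\ell_{x^\circ}(\lambda)\ge\ell_m(\lambda)-r|x^\circ-m|>0,$$
which contradicts (\ref{init}). $\Box$

\subsection{Proof of Lemma \ref{multiplex}.}

Consider the differential polynomials
$$A=(f')^2-ff'',\qquad B=(f'')^2-f'f''',\qquad H=\det\big(f^{(i+j)}\big)_{0\le i,j\le2}.$$
They have bidegrees $(2,2)$, $(2,4)$ and $(3,6)$. Let $L$ be a positive integer, $\phi$ a trigonometric polynomial, and
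$$f=\cos Lt+\delta\phi .$$
As $\delta\to0$ we have, in $C^\infty$,
\begin{equation}\label{ABH}
A=L^2+O(\delta),\quad B=L^4+O(\delta),\quad H=-\delta L^2(\partial_t^2+L^2)^2\phi+O(\delta^2).
\end{equation}
To check the last formula, note that at $\delta=0$ the symmetric matrix $(f^{(i+j)})$ annihilates $v=(L^2,0,1)^t$, and that its upper left $2\times2$ minor equals $-L^2$. So its adjugate is $-L^2vv^t$, which gives the stated linear term.

Define rational numbers $c_{ji}$ and $\Lambda_i$ by
$$\cos2j\theta=\sum_{i=0}^jc_{ji}\cos^{2i}\theta,\qquad \Lambda(y)=\prod_{l=1}^{2N}\Big(1-\frac y{4l^2}\Big)^3=\sum_{i=0}^{6N}\Lambda_iy^i .$$
For $1\le j\le N$ we put
$$\Gamma_j=\sum_{i=0}^jc_{ji}\,f^{2i}B^iA^{2(N-i)},\qquad V_j=\sum_{i=0}^{6N}\Lambda_i(-A)^iB^{6N-i}\,\partial_t^{2i}(\Gamma_jH).$$
Every term of $\Gamma_j$ has bidegree $(4N,4N)$. Every term of $V_j$ has bidegree $(16N+3,\,28N+6)$. For the function $f$ above, $\Gamma_j=L^{4N}\cos(2jLt)+O(\delta)$.

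Now let $u_1,\dots,u_N$ be real trigonometric polynomials, and let $L$ exceed their degrees. Put
$$\psi=2\sum_{l=1}^Nu_l(t)\cos(2lLt).$$
All frequencies of $\psi$ exceed $L$ in absolute value. So there is a real trigonometric polynomial $\phi$, without constant term, such that $-(\partial_t^2+L^2)^2\phi=\psi$. With this $\phi$, (\ref{ABH}) gives, in $C^\infty$,
\begin{equation}\label{limit}
\lim_{\delta\to0^+}\frac{V_j[f]}{\delta L^{28N+2}}=\Lambda(-L^{-2}\partial_t^2)\big(\psi\cos2jLt\big).
\end{equation}

By the product formula for cosines,
$$\psi\cos2jLt=u_j+\sum_{l=1}^{2N}v_{jl}(t)\cos(2lLt),$$
where the trigonometric polynomials $v_{jl}$ do not depend on $L$. The operator in (\ref{limit}) multiplies $e^{imt}$ by $\Lambda(m^2/L^2)$. On the frequencies of $u_j$ this factor tends to $1$ as $L\to\infty$. The remaining frequencies have the form $m=\pm2lL+O(1)$ with $1\le l\le2N$. There the factor is $O(L^{-3})$, because $\Lambda$ has a triple zero at $4l^2$, so these terms are $O(L^{-1})$ in $C^2$.

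Hence the right hand side of (\ref{limit}) tends to $u_j$ in $C^2$ as $L\to\infty$. Choosing first $L$ large and then $\delta$ small, we obtain the Lemma. $\Box$

\section{Appendix.}

\subsection{The geodesic flow of the normalized metric.}

\begin{lemma}\label{complete}
Let $(M^n,g)$ be closed, $n\ge5$, and let $U,\hat g$ be as in (\ref{confdata}). Then almost every unit speed geodesic of $(U,\hat g)$ is defined for all time.
\end{lemma}

{\it Proof:} We have $|X\log\Omega|\le\Omega^{-5/4}|d\Omega|_g$ and $dV_{\hat g}=\Omega^{n/4}dV_g$. So $X\log\Omega\in L^1(\mu)$.

Let $T_+(v)$ be the forward time of existence of the orbit of $v\in Y$. The local flow $\Phi_t$ is a measure-preserving injection of $\{T_+>t\}$ into $Y$. Hence, for every $T>0$,
$$\int_Y\int_0^{\min(T,T_+(v))}|X\log\Omega|(\Phi_tv)\,dt\,d\mu(v)\le T\,\|X\log\Omega\|_{L^1(\mu)}<\infty .$$
So for almost every $v$ the function $\log\Omega$ is bounded along the orbit up to time $\min(T,T_+(v))$. The sets $\{\Omega\ge c\}$, $c>0$, are compact subsets of $U$. Such an orbit therefore remains in a compact subset of $Y$, which forces $T_+(v)>T$. We let $T\to\infty$ through the integers, and argue in the same way for negative times. $\Box$

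\subsection{Smooth natural vector fields can be replaced by polynomial ones.}

\begin{lemma}\label{smooth}
Let $P$ be a local Riemannian invariant of weight $-w$. Suppose that $P\ge div_iZ^i$ for all metrics, where $Z$ is a natural vector field which depends smoothly on a finite jet of the metric. Then the same inequality holds for some linear combination $Z$ of partial contractions, with one free index, of factors $\nabla^{(m_i)}R$ with $\sum_i(m_i+2)=w-1$.
\end{lemma}

{\it Proof:} Write a metric in normal coordinates and put $(g_t)_{ab}(y)=g_{ab}(ty)$. At the origin, Taylor's formula gives
$$Z(g_t)=\sum_{j<w}t^jZ_j(g)+O(t^w),\qquad div\,Z(g_t)=\sum_{j<w}t^{j+1}div\,Z_j(g)+O(t^{w+1}).$$
Here $Z_j$ is a polynomial natural vector field, homogeneous of order $j$ in the derivatives of the metric. By Weyl's invariant theory \cite{gilkey}, it is a linear combination of partial contractions with $\sum_i(m_i+2)=j$. Also $P(g_t)=t^wP(g)$ at the origin.

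Suppose that $div\,Z_j\not\equiv0$ for some $j<w-1$, and take the least such $j$. Letting $t\to0^+$, we find that $div\,Z_j\le0$ for all metrics. But every jet of a metric occurs on $S^n$, where $div\,Z_j$ has integral zero. So $div\,Z_j\equiv0$, a contradiction. We may therefore divide the inequality by $t^w$ and let $t\to0^+$. This gives $P\ge div\,Z_{w-1}$. $\Box$

\begin{thebibliography}{99}
\bibitem{adler} A.~Adler, {\it Some recursively unsolvable problems in analysis}, Proc. Amer. Math. Soc. 22 (1969).
\bibitem{a4} S.~Alexakis, {\it The decomposition of global conformal invariants IV: A proposition on local Riemannian invariants}, arXiv preprint, 2009.
\bibitem{abook} S.~Alexakis, {\it The decomposition of global conformal invariants}, Ann. of Math. Studies 182, Princeton University Press, 2012.
\bibitem{branson} T.~Branson, {\it Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. 347 (1995).
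\bibitem{cklty} J.~S.~Case, A.~Khaitan, Y.-J.~Lin, A.~J.~Tyrrell, W.~Yuan, {\it Local and global conformal invariants of submanifolds}, arXiv:2604.08372.
\bibitem{cgy} S.-Y.~A.~Chang, M.~Gursky, P.~Yang, {\it A conformally invariant sphere theorem in four dimensions}, Publ. Math. IH\'ES 98 (2003).
\bibitem{dl} J.~Denef, L.~Lipshitz, {\it Power series solutions of algebraic differential equations}, Math. Ann. 267 (1984).
\bibitem{ds} S.~Deser, A.~Schwimmer, {\it Geometric classification of conformal anomalies in arbitrary dimensions}, Phys. Lett. B 309 (1993).
\bibitem{gilkey} P.~Gilkey, {\it Invariance theory, the heat equation, and the Atiyah--Singer index theorem}, 2nd ed., CRC Press, 1995.
\bibitem{hn} H.~Hatami, S.~Norine, {\it Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. 24 (2011).
\bibitem{hm} M.~Hochman, T.~Meyerovitch, {\it A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. 171 (2010).
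\bibitem{hopf} E.~Hopf, {\it Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. USA 34 (1948).
\bibitem{krengel} U.~Krengel, {\it Ergodic theorems}, de Gruyter, 1985.
\bibitem{lan} T.~Lan, {\it Regularity of critical immersions for scale-invariant curvature energies in even dimensions}, arXiv:2609.39606.
\bibitem{martino} D.~Martino, {\it A duality theorem for a four dimensional Willmore energy}, arXiv preprint, 2023.
\bibitem{mat} Yu.~Matiyasevich, {\it Hilbert's tenth problem}, MIT Press, 1993.
\bibitem{mn} A.~Mondino, H.~T.~Nguyen, {\it Global conformal invariants of submanifolds}, Ann. Inst. Fourier 68 (2018).
\bibitem{nw} A.~Nabutovsky, S.~Weinberger, {\it Variational problems for Riemannian functionals and arithmetic groups}, Publ. Math. IH\'ES 92 (2000).
\bibitem{tarski} A.~Tarski, {\it A decision method for elementary algebra and geometry}, University of California Press, 1951.
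\bibitem{wiener} N.~Wiener, {\it The ergodic theorem}, Duke Math. J. 5 (1939).
\end{thebibliography}
\end{document}
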